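\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\sh}{\mathfrak{s}}

\title[Prime Values of $\lfloor p^c\rfloor$]{Prime Values of $\lfloor p^c\rfloor$ for Rational Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By applying the Maynard--Tao sieve near the powers of a Pisot number, we prove that there are rational numbers $c>1$ for which $\lfloor p^c\rfloor$ is prime for infinitely many primes $p$. This holds for $c=1+1/N$ with infinitely many integers $N$, and for a positive proportion of the rationals in $(1,2)$. It follows from a general result which produces arbitrarily long tuples of primes, each of which is the integer part of a fixed rational power of each of its predecessors.
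\end{abstract}

\maketitle

\section{Introduction and statement of results}

For non-integral $c>1$, the sequence $\lfloor n^c\rfloor$ is one of the few sparse sequences in one variable in which primes can be detected. Piatetski-Shapiro \cite{PS} proved in 1953 that it contains the expected number of primes when $c<12/11$. The range has been widened many times; for instance, Rivat and Wu \cite{RW} obtained a lower bound of the right order for $c<243/205$.

The problem changes character when the variable is also required to be prime. For $c>1$, put
\[
\Pi_c(x)=\#\{p\le x:\lfloor p^c\rfloor\text{ is prime}\},\qquad \mathcal{C}=\{c>1:\Pi_c(x)\to\infty\text{ as }x\to\infty\}.
\]
One expects that every non-integral $c>1$ lies in $\mathcal C$, and indeed that
\begin{equation}
\label{eqn:conj}
\Pi_c(x)\sim\frac{x}{c(\log x)^2}.
\end{equation}
This is a binary problem of the same nature as the twin prime conjecture. Balog \cite{Balog} proved that for Lebesgue almost every $c>1$, the ratio of the left side of \eqref{eqn:conj} to the right side has upper limit at least $1$. An average over $c$ gives no information about a countable set of exponents, and to our knowledge no rational or algebraic number has been shown to lie in $\mathcal C$. For a fixed exponent, Banks, Guo, and Shparlinski \cite{BGS} proved that $\lfloor p^c\rfloor$ infinitely often has a bounded number of prime factors, at most eight if $c$ is close to $1$. The parity phenomenon prevents a weighted sieve of this kind from producing primes.

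For linear problems, the sieve of Maynard \cite{Maynard} and Tao evades this obstruction by finding $m$ primes among $k$ linear forms, without specifying which $m$. The method is flexible \cite{Maynard2}. It has been applied to primes in Beatty sequences by Chua, Park, and Smith \cite{CPS} and by Baker and Zhao \cite{BZ}, and to the numbers $\lfloor (n+h_j)^c\rfloor$, which share a single exponent, by Li and Pan \cite{LP}. Much earlier, Ramachandra \cite{Ram} had studied a binary inequality in primes by showing that among sufficiently many real numbers, some two have a ratio for which it is soluble.

Our main result is a statement of this type for a family of distinct exponents.

\begin{theorem}
\label{thm:main}
Fix $0<\epsilon<1$. There is an effectively computable $\delta=\delta(\epsilon)\in(0,\frac1{10})$ with the following property. Let $m\ge2$ and $k\ge e^{8m/\delta}$, and let
\[
a_1<a_2<\cdots<a_k\le(1+\delta)a_1
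\]
be positive integers. Then there is a subset $\{b_1<\cdots<b_m\}$ of $\{a_1,\ldots,a_k\}$ for which the system
\begin{equation}
\label{eqn:system}
0<p_i^{\,b_j/b_i}-p_j<p_i^{-\delta/2}\qquad(1\le i<j\le m)
\end{equation}
has infinitely many solutions in primes $p_1,\ldots,p_m$. Moreover, there are arbitrarily large $Y$ such that at least $Y^{1-\epsilon}$ primes $p_1\le Y$ occur in a solution.
\end{theorem}

The inequalities \eqref{eqn:system} imply that $p_j=\lfloor p_i^{b_j/b_i}\rfloor$. Taking $m=2$ and making three different choices of the $a_j$, we obtain the following.

\begin{corollary}
\label{cor:rational}
The set $\mathcal C$ contains rational numbers. More precisely:
\begin{enumerate}
\item There are infinitely many integers $N$ such that $\lfloor p^{1+1/N}\rfloor$ is prime for infinitely many primes $p$.
\item There are effectively computable absolute constants $k_0$ and $c_0>1$ such that for every rational $c\in(1,c_0)$, at least one of $c,c^2,\ldots,c^{k_0}$ lies in $\mathcal C$.
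\item For large $M$, there are $\gg M^2$ rational numbers in $\mathcal C\cap(1,2)$ with denominator at most $M$.
\end{enumerate}
\end{corollary}

As with bounded gaps between primes, we obtain finite lists which must contain a member of $\mathcal C$, but we cannot name the member. We do not prove \eqref{eqn:conj} for any $c$.

Theorem \ref{thm:main} can also be read as a statement about differences of prime powers. Consecutive $N$-th powers near $q^N$ are about $Nq^{N-1}$ apart. We can beat this spacing by a power of $q$ while keeping both variables prime.

\begin{corollary}
\label{cor:powers}
There is an absolute constant $\delta_0>0$ such that, for infinitely many integers $N$, the inequality
\[
0<p^{N+1}-q^N<q^{N-1-\delta_0}
\]
has infinitely many solutions in primes $p$ and $q$.
\end{corollary}

To prove Theorem \ref{thm:main}, we sieve the integer points close to the curve $(t^{a_1},\ldots,t^{a_k})$. The sieve needs an exponent of distribution exceeding a constant multiple of $1/\log k$. However, the relevant phases are linear combinations of the $t^{a_j}$, which can vanish to order $k-1$, so the usual derivative tests give savings that decay far too quickly with $k$. We get around this by taking $t$ close to a large power of a quadratic Pisot number. There the nearby integer points are traces of linear forms in a number of variables which is independent of $k$. The Taylor coefficients of the phases become quadratic numbers of small height, and each of them is either zero or not too small.

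Section 2 contains the estimates for exponential sums over primes that we need. In Section 3 we construct the points to be sieved and state a Bombieri--Vinogradov estimate for them, whose proof is completed in Section 4. In Section 5 we apply the sieve and deduce the results above.

\section{Estimates for Exponential Sums over Primes}

We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The letters $\Lambda,\mu,\varphi,\tau$ denote the usual arithmetic functions, and $\ell$ is always a prime. We use the following consequence of the Kusmin--Landau inequality and van der Corput's derivative tests \cite[Chapter 2]{GK}. There is an effective absolute constant $c_1\in(0,1)$ such that
\begin{equation}
\label{eqn:zeta_sum}
\sum_{v\in J}(v+\alpha)^{it}\ll\frac{M}{1+|t|}+M^{1-c_1}
\end{equation}
for every interval $J\subset[M,2M]$, every $\alpha\in[0,1]$, and $|t|\le M^{20}$. We set $\kappa=c_1/30$.

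Our first estimate goes back in spirit to Hal\'asz and Tur\'an \cite{HT}.

\begin{lemma}
\label{lem:halasz}
Fix $A,B>0$ and a smooth function $\psi$ supported in $[\frac13,4]$. Let $\chi$ be a Dirichlet character of modulus at most $(\log X)^B$, and put
\[
D(t)=\sum_n\Lambda(n)\chi(n)\psi(n/X)n^{it}.
\]
Let $\mathcal T$ be a set of at most $X^{\kappa}$ real numbers, pairwise at least $1$ apart, with $X^{1/2}\le|t|\le X^2$ for all $t\in\mathcal T$. Then
\[
\sum_{t\in\mathcal T}|D(t)|\ll X(\log X)^{-A}.
\]
\end{lemma}

\begin{proof}
The Vinogradov--Korobov zero-free region gives $D(t)\ll X(\log X)^{-A'}$ on $\mathcal T$ for every fixed $A'$; see \cite[Section 2]{MRT}. It therefore suffices to prove that
\begin{equation}
\label{eqn:two_thirds}
\sum_{t\in\mathcal T}\big(|D(t)|/X\big)^{2/3}\ll(\log X)^{O(1)}.
\end{equation}
Apply Heath-Brown's identity \cite{HB1} with the M\"obius function truncated at $(4X)^{1/10}$, and split the variables dyadically. This writes $D(t)$ as a combination of $(\log X)^{O(1)}$ sums. In each of them, $\Lambda$ is replaced by a convolution of at most $20$ factors whose lengths have product $\asymp X$, and any factor of length greater than $X^{1/9}$ has coefficients $1$ or $\log$. Since $u\mapsto u^{2/3}$ is subadditive, we may prove \eqref{eqn:two_thirds} for each such sum $D_0(t)$ separately.

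Suppose that some factor has length greater than $X^{1/9}$. We split that variable into residue classes and use \eqref{eqn:zeta_sum} with partial summation. This gives $D_0(t)\ll X^{1-2\kappa}$, which is enough.

Otherwise we group the factors into three Dirichlet polynomials $A_1,A_2,A_3$ with divisor-bounded coefficients, where $A_j$ is supported on $v\asymp M_j$ and $M_j\ge X^{1/9}$. For $l\in\Z$, let $A_{j,l}(t)$ be the maximum of $|A_j(t+u)|/M_j$ over $l\le u\le l+1$. The Hal\'asz--Montgomery inequality \cite[Lemma 1.7]{Mont} and \eqref{eqn:zeta_sum} show that, uniformly in $l$,
\[
\sum_{t\in\mathcal T}A_{j,l}(t)^2\ll\frac{(\log X)^{O(1)}}{M_j}\big(M_j\log X+X^\kappa M_j^{1-c_1}\big)\ll(\log X)^{O(1)}.
\]
By Mellin inversion of $\psi$,
\[
|D_0(t)|/X\ll\sum_{l\in\Z}(1+|l|)^{-3}A_{1,l}(t)A_{2,l}(t)A_{3,l}(t).
\]
Now \eqref{eqn:two_thirds} follows from subadditivity and H\"older's inequality.
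\end{proof}

We next fix the parameters used in the rest of the paper. Given $\epsilon$, choose an integer $R$ so large that
\[
\eta:=\frac{1}{R+\frac12}\le\min\Big\{\frac{\epsilon}{4},\frac{\kappa}{5}\Big\},\qquad\text{and put}\qquad\delta:=10^{-5}\eta^2.
\]
For large $x$, write
\[
\LL=\log x,\qquad \sigma=x^{-\eta},\qquad H=x^{9\delta}.
\]
Then $\eta<1/100$, and
\begin{equation}
\label{eqn:params}
x\sigma^R=x^{\eta/2},\qquad x\sigma^{R+1}=x^{-\eta/2},\qquad H^R\le x^{\eta/10^4}.
\end{equation}
Implied constants may depend on $R$, on $a_1,\ldots,a_k$, and on fixed exponents of $\LL$. Finally, we define
\[
\Lambda_Q(n)=\frac{Q}{\varphi(Q)}\mathbf 1_{(n,Q)=1}.
\]

\begin{proposition}
\label{prop:expsums}
Fix $A,B>0$. Let $x\le X\le x^{1+\delta}$, let $I\subset[X,2X]$ be an interval of length $O(\sigma X)$, and let $Q\le\LL^B$. For a smooth real function $F$ on $I$, put
\[
S(F)=\sum_{n\in I}\big(\Lambda(n)-\Lambda_Q(n)\big)e(F(n)).
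\]
Call a real number $T$ \emph{allowed} if $T=0$ or $x/H\ll|T|\ll xH$.
\begin{enumerate}
\item Suppose that $|t^2F''(t)|\asymp Z_1$ and $|t(t^2F''(t))'|\asymp Z_2$ on $I$, where
\[
Z_1\sigma^2\ge x^{\eta/3},\qquad Z_2\sigma^3\ge x^{\eta/3},\qquad Z_1,Z_2\ll xH.
\]
Then $S(F)\ll\sigma Xx^{-\eta/13}$.
\item Suppose that $T$ is allowed and $\|h\lambda\|\ge1/(hH^2)$ for all integers $h\ge1$. Then $S(\lambda t+T\log t)\ll\sigma Xx^{-\eta/13}$.
\item Let $\lambda\in b^{-1}\Z$, where $b\le\LL^B$ and every prime factor of $b$ divides $Q$. Let $\mathcal T$ be a set of at most $H^R$ allowed numbers, pairwise $\gg x/H$ apart. Then
\[
\sum_{T\in\mathcal T}|S(\lambda t+T\log t)|\ll\sigma X\LL^{-A}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For the first two parts we use Vaughan's identity \cite[Section 13.4]{IK} with both parameters equal to $X^{1/3}$, together with $\mathbf 1_{(n,Q)=1}=\sum_{u\mid(n,Q)}\mu(u)$. Up to a factor $x^{o(1)}$, this bounds $S(F)$ by sums of the two types
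\[
S_1=\sum_{u\le X^{1/3}}\max_{J\subset I}\Big|\sum_{uv\in J}e(F(uv))\Big|,\qquad
S_2=\sum_{M<u\le2M}\ \sum_{uv\in I}\alpha_u\beta_ve(F(uv)).
\]
Here $J$ runs over intervals, $|\alpha_u|,|\beta_v|\le1$, and $X^{1/3}\ll M\ll X^{1/2}$.

(1) We use the second derivative test \cite[Theorem 2.2]{GK}: if $|f''|\asymp\Delta\ll1$ on an interval of length $Y$, then the sum of $e(f(v))$ over it is $O(Y\Delta^{1/2}+\Delta^{-1/2})$. In $S_1$, put $N=X/u$. The inner sum has length $O(\sigma N)$ and $\Delta=Z_1/N^2$, so it is
\[
\ll\sigma N\big(Z_1^{1/2}N^{-1}+(Z_1\sigma^2)^{-1/2}\big)\ll\sigma Nx^{-\eta/6}.
\]
Thus $S_1\ll\sigma X\LL x^{-\eta/6}$. This bound uses only the hypotheses on $Z_1$.

In $S_2$, put $N=X/M$. By the Cauchy--Schwarz inequality,
\[
|S_2|^2\ll N\sum_{u_1,u_2}\Big|\sum_{u_1v,\,u_2v\in I}e\big(F(u_1v)-F(u_2v)\big)\Big|.
\]
The inner sum has length $O(\sigma N)$, and it is empty unless $h=|u_1-u_2|\ll\sigma M$. With $G(t)=t^2F''(t)$, the second derivative of its phase is $v^{-2}(G(u_1v)-G(u_2v))$. For $h\ge1$ this has size $\Delta=Z_2h/(MN^2)$, and $\Delta\ll H\sigma$ because $N^2\gg x$. Summing over $u_1$ and $h$, we get
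\[
|S_2|^2\ll(\sigma X)^2\big((\sigma M)^{-1}+(H\sigma)^{1/2}+(Z_2\sigma^3)^{-1/2}\big)\ll(\sigma X)^2x^{-\eta/6}.
\]

(2) By Dirichlet's theorem, there is a reduced fraction $l/q$ with $q\le X^{1/2}$ and $|q\lambda-l|\le X^{-1/2}$. The hypothesis on $\lambda$ forces $q\ge X^{1/2}H^{-2}$. In $S_2$, the factor $e(T\log uv)$ can be absorbed into the coefficients. Vinogradov's estimates for linear phases \cite[Section 13.5]{IK} then give $S_2\ll X^{5/6+o(1)}$, and they give the same bound for $S_1$ if $T=0$. If $T\ne0$, we bound $S_1$ as in part (1), with $Z_1=|T|$.

(3) For $T=0$, we split $n$ into classes modulo $bQ$. The bound then follows from the Siegel--Walfisz theorem for short intervals \cite{PPS}: on intervals of length at least $X^{2/3}$, and for moduli up to a fixed power of $\LL$, the prime number theorem in progressions holds with a saving of any power of $\LL$.

For $T\ne0$, the contribution of $\Lambda_Q$ is acceptable by the bound for $S_1$ and \eqref{eqn:params}. Expanding $e(\lambda n)$ in characters modulo $b$, it remains to bound
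\[
\sum_{T\in\mathcal T\setminus\{0\}}\Big|\sum_{n\in I}\Lambda(n)\chi(n)n^{2\pi iT}\Big|.
\]
Replace $\mathbf 1_I(n)$ by $g(\log n)$, where $g$ is the indicator function of $\log I$ smoothed at scale $\sigma^2$. The total error is $O(H^R\sigma^2X\LL)$. The Fourier transform of $g$ is $O(\sigma)$, and it is negligible beyond $\sigma^{-3}$. Taking $\psi=1$ on $[\frac12,3]$ in Lemma \ref{lem:halasz}, we are left with
\[
\sigma\sum_{T\in\mathcal T\setminus\{0\}}\int_{|u|\le\sigma^{-3}}|D(2\pi T+u)|\,du.
\]
The ranges of integration are disjoint and are covered by at most $x^{4\eta}\le X^\kappa$ unit intervals. Lemma \ref{lem:halasz} completes the proof.
\end{proof}

\section{A Bombieri--Vinogradov Estimate near Powers of a Pisot Number}

Let $K=\Q(\sqrt{17})$, let $\alpha'$ be the conjugate of $\alpha\in K$, and let $\Tr\alpha=\alpha+\alpha'$. The ring of integers of $K$ is $\OO=\Z[\omega]$, where
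\[
\omega=\frac{3+\sqrt{17}}{2},\qquad \omega\omega'=-2,\qquad |\omega'|<\omega^{-2/5}.
\]
Since $\Tr\omega=3$ and $\omega^2=3\omega+2$, the integer $\Tr\omega^n$ is odd for every $n\ge1$. This is our reason for preferring $\omega$ to a unit.

Fix $a_1<\cdots<a_k\le(1+\delta)a_1$. Let $D_0>\max\{a_k,17\}$ be a parameter tending to infinity, and set
\[
W=\prod_{\ell\le D_0}\ell,\qquad E=(W^2)!,\qquad x=\omega^{a_1E},\qquad U_j=\omega^{(a_j-a_1)E},\qquad X_j=U_jx.
\]
Then $W\le\LL$, $1\le U_j\le x^\delta$, and $|U_j'|\le1$. For $\by=(y_1,\ldots,y_R)\in\OO^R$, define the integers
\begin{equation}
\label{eqn:forms}
L_j(\by)=\Tr\Big(X_j+U_j\sum_{r=1}^Ra_j^ry_r\Big),\qquad1\le j\le k.
\end{equation}
All sums over $\by$ will run over the lattice $\Gamma=(W\OO)^R$. For odd $\ell\mid W$ we have $\omega^E\equiv1\pmod\ell$, so $\Tr X_j\equiv2\pmod\ell$. As $\Tr X_j$ is odd, it follows that
\begin{equation}
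\label{eqn:coprime}
(L_j(\by),W)=1\qquad(\by\in\Gamma).
\end{equation}

We embed $K^R$ in $\R^{2R}$ by $\by\mapsto(y_1,\ldots,y_R,y_1',\ldots,y_R')$, so that the dot product of $\xi,\by\in K^R$ is $\xi\cdot\by=\Tr\sum_r\xi_ry_r$. Consider the curve
\[
\gamma(s)=\Big(xs,\ \frac{xs^2}{2!}-x^{-2\delta},\ \frac{xs^3}{3!},\ \ldots,\ \frac{xs^R}{R!},\ 0,\ldots,0\Big),\qquad\sigma\le s\le2\sigma.
\]
The shift in the second coordinate will fix the signs in \eqref{eqn:system}. Choose a nonzero smooth function $\phi:\R^{2R}\to[0,1]$ supported in $[-1,1]^{2R}$. Put $\Phi(\mathbf z)=\phi(x^{3\delta}\mathbf z)$, and give each $\by\in\Gamma$ the weight
\[
\rho(\by)=\int_\sigma^{2\sigma}\Phi(\by-\gamma(s))\,ds.
\]
The expected total weight is $V=\sigma V_0$, where
\[
V_0=\frac{1}{\operatorname{covol}\Gamma}\int_{\R^{2R}}\Phi\asymp W^{-2R}x^{-6R\delta}.
\]

\begin{lemma}
\label{lem:geometry}
Let $x$ be large. If $\Phi(\by-\gamma(s))\ne0$, then $L_j(\by)$ is the integer nearest to $X_je^{a_js}$ for every $j$, and
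\[
0<L_i(\by)^{a_j/a_i}-L_j(\by)<L_i(\by)^{-\delta/2}\qquad(i<j).
\]
For each $i$ and each integer $n$, the points $\by$ with $L_i(\by)=n$ have total weight $O(1/x)$.
\end{lemma}

\begin{proof}
In \eqref{eqn:forms}, the conjugate of the expression in parentheses is $O(x^{-3\delta})$. By \eqref{eqn:params}, truncating the Taylor series of $X_je^{a_js}$ after the term $s^R$ causes an error $O(U_jx^{-\eta/2})$. Hence
\[
L_j(\by)=X_je^{a_js}-a_j^2U_jx^{-2\delta}+O(U_jx^{-3\delta}),
\]
which proves the first claim. Taking logarithms gives
\[
\frac{\log L_j(\by)}{a_j}=E\log\omega+s-(a_j+o(1))x^{-1-2\delta}.
\]
Thus for $i<j$, the number $(a_j/a_i)\log L_i(\by)-\log L_j(\by)$ is positive and $O(x^{-1-2\delta})$. The second claim follows, since $L_i(\by),L_j(\by)\le2x^{1+\delta}$.

A nonzero element of $\OO$ has norm at least $1$ in absolute value, so for each $s$ there is at most one $\by$ with $\Phi(\by-\gamma(s))\ne0$. The $s$ with $|X_ie^{a_is}-n|\le\frac12$ have measure $O(1/x)$, and this proves the last claim.
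\end{proof}

We turn to the local densities. If $\ell\nmid W$ and $i\ne j$, then $(L_i,L_j)$ maps $(\OO/\ell\OO)^R$ onto $(\Z/\ell\Z)^2$. Indeed, the trace form is nondegenerate modulo $\ell$, so a dependence between the linear parts would give $h_iU_ia_i^r+h_jU_ja_j^r\equiv0$ for $r=1,2$. This forces $h_i\equiv h_j\equiv0$, because $U_i,U_j,a_i,a_j$, and $a_i-a_j$ are invertible modulo $\ell$.

For $J\subset\{1,\ldots,k\}$, let $g_\ell(J)$ be the proportion of $\by\in(\OO/\ell\OO)^R$ such that $\ell\mid L_j(\by)$ for all $j\in J$. For $i\notin J$, let $g_\ell^{(i)}(J)$ be the same proportion among those $\by$ with $\ell\nmid L_i(\by)$. By the previous paragraph,
\begin{equation}
\label{eqn:local}
g_\ell(J)=g_\ell^{(i)}(J)=\ell^{-|J|}\quad\text{if }|J|\le1,\qquad g_\ell(J),\ g_\ell^{(i)}(J)\le2\ell^{-2}\quad\text{if }|J|\ge2.
\end{equation}

From now on, $\bd=(d_1,\ldots,d_k)$ is a tuple of squarefree positive integers coprime to $W$. We write $[\bd]$ for their least common multiple, and $\sh(\bd)$ for the product of the primes which divide at least two of them. The notation $\bd\mid L(\by)$ means that $d_j\mid L_j(\by)$ for all $j$. Put $g(\bd)=\prod_\ell g_\ell(\{j:\ell\mid d_j\})$, and define $g^{(i)}(\bd)$ in the same way when $d_i=1$. In the following theorem, the essential point is that the level $x^\delta$ does not depend on $k$.

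\begin{theorem}
\label{thm:BV}
For any fixed $A>0$ and $1\le i\le k$, we have
\begin{equation}
\label{eqn:BV1}
\sum_{[\bd]\le x^\delta}\tau([\bd])^{2k}\Big|\sum_{\bd\mid L(\by)}\rho(\by)-Vg(\bd)\Big|\ll\frac{V}{\LL^A}
\end{equation}
and
\begin{equation}
\label{eqn:BV2}
\sum_{\substack{[\bd]\le x^\delta\\ d_i=1}}\tau([\bd])^{2k}\Big|\sum_{\bd\mid L(\by)}\rho(\by)\Lambda(L_i(\by))-\frac{W}{\varphi(W)}Vg^{(i)}(\bd)\Big|\ll\frac{V}{\LL^A}.
\end{equation}
\end{theorem}

We deduce this from the next proposition, whose proof occupies Section 4.

\begin{proposition}
\label{prop:BV}
Fix $A,B>0$.
\begin{enumerate}
\item If $q\le x^\delta$ is coprime to $W$ and $\Psi$ is a function on $(\OO/q\OO)^R$ with $|\Psi|\le1$ and mean value $\mathbb E\Psi$, then
\[
\sum_{\by}\rho(\by)\Psi(\by)=V\,\mathbb E\Psi+O(Vx^{-\eta/3}).
\]
\item Suppose that $[\bd]\le x^\delta$, $d_i=1$, and $\sh(\bd)\le\LL^B$. With $Q=W\sh(\bd)$, we have
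\[
\sum_{\bd\mid L(\by)}\rho(\by)\,(\Lambda-\Lambda_Q)(L_i(\by))\ll\frac{V}{[\bd]\LL^A}+Vx^{-\eta/20}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
There are at most $x^{\delta+o(1)}$ tuples with $[\bd]\le x^\delta$, so errors of size $Vx^{-\eta/20+o(1)}$ per tuple are harmless. In particular, \eqref{eqn:BV1} follows from part (1) of the proposition.

In \eqref{eqn:BV2}, consider first the tuples with $\sh(\bd)>\LL^B$. We use $\Lambda(L_i(\by))\ll\LL$ and part (1). By \eqref{eqn:local}, these tuples contribute, apart from a harmless error,
\[
\ll V\LL^{1-B/2}\sum_{\substack{[\bd]\le x^\delta\\ d_i=1}}\tau([\bd])^{2k}\sh(\bd)^{1/2}\big(g(\bd)+g^{(i)}(\bd)\big)\ll V\LL^{O_k(1)-B/2}.
\]
This is acceptable when $B$ is large.

For the remaining tuples, \eqref{eqn:coprime} shows that $\Lambda_Q(L_i(\by))=\frac{W}{\varphi(W)}\Lambda_{\sh(\bd)}(L_i(\by))$. Also, $g_\ell$ and $g_\ell^{(i)}$ agree at the primes not dividing $\sh(\bd)$. Part (1) and the Chinese remainder theorem therefore give
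\[
\sum_{\bd\mid L(\by)}\rho(\by)\Lambda_Q(L_i(\by))=\frac{W}{\varphi(W)}Vg^{(i)}(\bd)+O(V\LL x^{-\eta/3}).
\]
We conclude by part (2), since $\sum_{[\bd]\le x^\delta}\tau([\bd])^{2k}/[\bd]\ll\LL^{O_k(1)}$.
\end{proof}

\section{Proof of Proposition \ref{prop:BV}}

We expand the weights by Poisson summation, which already proves part (1). For part (2), we sort the frequencies according to the three cases of Proposition \ref{prop:expsums}.

\subsection{Reduction to exponential sums}

The lattice dual to $\Gamma$ is $\Gamma^*=((W\sqrt{17})^{-1}\OO)^R$. For $\beta\in K^R$, Poisson summation gives
\begin{equation}
\label{eqn:poisson}
\sum_{\by\in\Gamma}\Phi(\by-\gamma(s))e(\beta\cdot\by)=\sum_{\xi\in\beta+\Gamma^*}c(\xi)e(P_\xi(s)),\qquad P_\xi(s)=x\sum_{r=1}^R\frac{\xi_rs^r}{r!},
\end{equation}
where
\[
c(\xi)=\frac{e(-\xi_2x^{-2\delta})}{\operatorname{covol}\Gamma}\int_{\R^{2R}}\Phi(\mathbf z)e(\xi\cdot\mathbf z)\,d\mathbf z.
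\]
Thus $|c(\xi)|\le c(0)=V_0$. Since $\phi$ is smooth, the terms in which some $|\xi_r|$ or $|\xi_r'|$ exceeds $x^{4\delta}$ contribute $O(V_0x^{-10})$. We discard them from now on. This leaves $O((W^2x^{8\delta})^R)$ frequencies, which is at most $H^R$ for large $x$.

We will always have $\beta\in((q\sqrt{17})^{-1}\OO)^R$ for some $q\le x^\delta$, so that $17Wq\xi_r\in\OO$. Let $\zeta$ be a linear combination, with bounded integer coefficients, of the coordinates of one or two of the remaining frequencies. Then $|\zeta|,|\zeta'|\ll x^{4\delta}$, and $|\zeta\zeta'|\ge(17Wq)^{-2}$ unless $\zeta=0$. Consequently
\begin{equation}
\label{eqn:liouville}
\zeta=0\qquad\text{or}\qquad H^{-1}\le|\zeta|\le H.
\end{equation}
As $H^2\sigma=o(1)$, a nonzero polynomial $\sum_{r\le R}\zeta_rs^r/r!$ with such coefficients $\zeta_r$ is asymptotic to its lowest nonzero term, uniformly for $\sigma\le s\le2\sigma$.

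To prove part (1), expand $\Psi$ in the $q^{2R}$ characters $\by\mapsto e(\beta\cdot\by)$ of $(\OO/q\OO)^R$, apply \eqref{eqn:poisson}, and integrate over $s$. Since $(q,W)=1$, the frequency $\xi=0$ occurs only for the trivial character, and it contributes $V\,\mathbb E\Psi$. If $\xi\ne0$, then $|P_\xi'(s)|\gg x\sigma^{R-1}/H$, and $P_\xi'$ has boundedly many intervals of monotonicity. The first derivative test and \eqref{eqn:params} give
\[
\int_\sigma^{2\sigma}e(P_\xi(s))\,ds\ll\sigma Hx^{-\eta/2}.
\]
The total error is $O(Vq^{2R}H^{R+1}x^{-\eta/2})=O(Vx^{-\eta/3})$, which proves part (1).

For part (2), write $a=a_i$, $X=X_i$, and $f=\Lambda-\Lambda_Q$, and let $\langle t\rangle$ be the integer nearest to $t$. By Lemma \ref{lem:geometry}, we may replace $f(L_i(\by))$ by $f(\langle Xe^{as}\rangle)$ inside the integral defining $\rho(\by)$. We detect each condition $d_j\mid L_j(\by)$ by additive characters. For $\bh=(h_1,\ldots,h_k)$ with $0\le h_j<d_j$, define $\beta(\bh)\in K^R$ by
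\[
\beta(\bh)_r=\sum_{j=1}^k\frac{h_j}{d_j}U_ja_j^r.
\]
By \eqref{eqn:poisson}, the sum in part (2) is bounded, up to a negligible error, by
\begin{equation}
\label{eqn:expanded}
\frac{V_0}{d_1\cdots d_k}\sum_{\bh}\ \sum_{\xi\in\beta(\bh)+\Gamma^*}|\mathcal J(\xi)|,\qquad
\mathcal J(\xi)=\int_\sigma^{2\sigma}f(\langle Xe^{as}\rangle)e(P_\xi(s))\,ds.
\end{equation}
Substitute $t=Xe^{as}$, and write $F_\xi(t)=P_\xi(s)$ and $I=[Xe^{a\sigma}+1,Xe^{2a\sigma}-1]$. Since $ds=(1+O(\sigma))\,dt/(aX)$, we obtain
\begin{equation}
\label{eqn:J}
\mathcal J(\xi)=\frac1{aX}\int_{-1/2}^{1/2}\sum_{n\in I}f(n)e(F_\xi(n+u))\,du+O(\sigma^2\LL).
\end{equation}

\subsection{Completing the proof}

By \eqref{eqn:params}, terms of size $O(\sigma x^{-\eta/13})$ in $\mathcal J(\xi)$ contribute $O(Vx^{-\eta/20})$ to \eqref{eqn:expanded}. We call such terms \emph{acceptable}.

Put $\xi_{R+1}=0$ and $\zeta_r=\xi_{r+1}-a\xi_r$ for $1\le r\le R$. Since $t\frac{d}{dt}=\frac1a\frac{d}{ds}$, we have
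\begin{equation}
\label{eqn:derivs}
t^2F_\xi''(t)=\frac{x}{a^2}\sum_{r=1}^R\frac{\zeta_rs^{r-1}}{(r-1)!},\qquad
t\big(t^2F_\xi''(t)\big)'=\frac{x}{a^3}\sum_{r=2}^R\frac{\zeta_rs^{r-2}}{(r-2)!}.
\end{equation}
We call $\xi$ \emph{degenerate} if $\zeta_2=\cdots=\zeta_{R-1}=0$. In that case $\xi_r=a^{r-2}\xi_2$ for $2\le r\le R$, and comparison with the Taylor series of $e^{as}$ gives
\begin{equation}
\label{eqn:degenerate}
F_\xi(t)=\lambda t+T\log t+C_\xi+O(Hx^{-\eta/2}),\qquad\lambda=\frac{\xi_2}{a^2U_i},\qquad T=-\frac{x\zeta_1}{a^2},
\end{equation}
where $C_\xi$ is constant. The effect of the error term on \eqref{eqn:J} is acceptable. The pair $(\lambda,T)$ determines a degenerate $\xi$. By \eqref{eqn:liouville}, each $T$ is allowed, and distinct values of $T$ arising from the same $\bh$ are $\gg x/H$ apart.

\subsection*{Case 1}
Suppose that $\xi$ is not degenerate. Each sum in \eqref{eqn:derivs} is then asymptotic to its lowest nonzero term, whose index is at most $R-1$. By \eqref{eqn:liouville}, the two expressions in \eqref{eqn:derivs} have orders of magnitude $Z_1,Z_2\le xH$ satisfying
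\[
Z_1\sigma^2,\ Z_2\sigma^3\ge x\sigma^R/H\ge x^{\eta/3}.
\]
Replacing $F_\xi(t)$ by $F_\xi(t+u)$, where $|u|\le\frac12$, multiplies the values of these expressions at $t+u$ by $1+O(1/X)$, and adds $O(Z_1/X)=o(Z_2)$ to the second. Proposition \ref{prop:expsums}(1) therefore applies for each $u$, and $\mathcal J(\xi)$ is acceptable.

\medskip

In the two remaining cases $\xi$ is degenerate. For $n\in I$ and $|u|\le\frac12$, we have
\[
T\log(n+u)=T\log n+Tu/X+O(H\sigma).
\]
Inserting \eqref{eqn:degenerate} into \eqref{eqn:J} and integrating over $u$, we find that, up to an acceptable error,
\begin{equation}
\label{eqn:J_degenerate}
\mathcal J(\xi)\ll\frac{|S(\lambda t+T\log t)|}{X(1+|\lambda+T/X|)}.
\end{equation}

\subsection*{Case 2}
Suppose that $\xi$ is degenerate and $\lambda\notin\Q$. Since $1\le|U_iU_i'|\le U_i\le x^\delta$, we have $|\lambda|,|\lambda'|\le x^{5\delta}$, and $b\lambda\in\OO$ for some positive integer $b\le x^{3\delta}$. For $h\ge1$, the element $b(h\lambda-\langle h\lambda\rangle)$ of $\OO$ is nonzero, and its conjugate is $O(bhx^{5\delta})$. Taking its norm gives
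\[
\|h\lambda\|\gg x^{-11\delta}/h.
\]
Proposition \ref{prop:expsums}(2) now shows that $\mathcal J(\xi)$ is acceptable.

\subsection*{Case 3}
Suppose that $\xi$ is degenerate and $\lambda\in\Q$. Here we save only powers of $\LL$, so we first show that very few $\bh$ are involved. Assume that a prime $\ell$ divides exactly one of $d_1,\ldots,d_k$, say $d_j$, and that $\ell\nmid h_j$. Then $j\ne i$, because $d_i=1$. The number $\zeta_2$ differs from
\[
\frac{h_j}{d_j}U_ja_j^2(a_j-a_i)
\]
by an element of $K$ whose denominator is prime to $\ell$. As $U_ja_j^2(a_j-a_i)$ is invertible modulo $\ell$, we get $\zeta_2\ne0$, a contradiction. Hence every $h_j/d_j$ has denominator dividing $\sh(\bd)$, and there are at most $\LL^{kB}$ such $\bh$.

Fix one of them. Then $17Q\xi_2\in\OO$, so $b\lambda U_i\in\OO$ with $b=17Qa^2$. No rational prime divides $U_i$ in $\OO$, since either $U_i=1$, or $U_i$ has odd trace and its norm is a power of $-2$. As $\lambda$ is rational, it follows that $\lambda\in b^{-1}\Z$. Note that $Q\le b\le\LL^{B+2}$, and that every prime factor of $b$ divides $Q$.

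The numerator in \eqref{eqn:J_degenerate} depends only on $T$ and on $\lambda$ modulo $1$. For fixed $T$, the sum of $(1+|\lambda+T/X|)^{-1}$ over the $|\lambda|\le H$ in one class modulo $1$ is $O(\LL)$. We apply Proposition \ref{prop:expsums}(3) to each of the $b$ classes. For every fixed $A'$, the bounds \eqref{eqn:J_degenerate} then contribute
\[
\ll\frac{V_0}{[\bd]}\cdot\LL^{kB}\cdot b\LL\cdot\sigma\LL^{-A'}
\]
to \eqref{eqn:expanded}. This is $O(V[\bd]^{-1}\LL^{-A})$ when $A'$ is large, and Proposition \ref{prop:BV} follows. \qed

\section{Proofs of Theorem \ref{thm:main} and Its Corollaries}

We use the Maynard--Tao weights in the smooth form of \cite{Polymath}. Put
\[
z=x^{\delta/2},\qquad\mathfrak B=\frac{\varphi(W)}{W}\log z.
\]
For a smooth, compactly supported $F:\R^k\to\R$, define
\[
\lambda_{\bd}=\mu(d_1)\cdots\mu(d_k)\,F\Big(\frac{\log d_1}{\log z},\ldots,\frac{\log d_k}{\log z}\Big).
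\]
In our setting a large prime can divide two of the forms $L_j$. The following variant of \cite[Lemma 4.1]{Polymath} shows that this does not affect the main terms.

\begin{lemma}
\label{lem:sieve}
For any densities $g_\ell(J)$ satisfying \eqref{eqn:local}, we have
\[
\sum_{\bd,\be}\lambda_{\bd}\lambda_{\be}\,g([d_1,e_1],\ldots,[d_k,e_k])=\Big(\int_{[0,\infty)^k}(\partial_1\cdots\partial_kF)^2+o(1)\Big)\mathfrak B^{-k}.
\]
\end{lemma}

\begin{proof}
Write $e^{t_1+\cdots+t_k}F(\mathbf t)=\int h(\mathbf u)e^{-i\mathbf u\cdot\mathbf t}\,d\mathbf u$, where $h$ decays rapidly. Put $s_j=(1+iu_j)/\log z$ and $\tilde s_j=(1+iv_j)/\log z$. The sum is the integral of $h(\mathbf u)h(\mathbf v)$ against an Euler product, which by \eqref{eqn:local} equals
\[
\prod_{\ell\nmid W}\Big(1-\frac1\ell\sum_{j=1}^k\big(\ell^{-s_j}+\ell^{-\tilde s_j}-\ell^{-s_j-\tilde s_j}\big)+O(\ell^{-2})\Big)
=(1+o(1))\prod_{j=1}^k\frac{\zeta_W(1+s_j+\tilde s_j)}{\zeta_W(1+s_j)\zeta_W(1+\tilde s_j)}.
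\]
Here $\zeta_W$ is the Riemann zeta function with the factors at $\ell\mid W$ removed, and we used that $D_0\to\infty$. The product is $O(\LL^{3k})$, so we may restrict to $|u_j|,|v_j|\le\LL^{1/3}$. In that range $\zeta_W(1+s)\sim\varphi(W)/(Ws)$ at each of the arguments above, and the product is
\[
(1+o(1))\mathfrak B^{-k}\prod_{j=1}^k\frac{(1+iu_j)(1+iv_j)}{2+iu_j+iv_j}.
\]
We remove the restriction on $\mathbf u,\mathbf v$ and insert $(2+iu+iv)^{-1}=\int_0^\infty e^{-t(2+iu+iv)}\,dt$. Integrating over $\mathbf u$ and $\mathbf v$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a function $G$ supported in the simplex $\{\mathbf t\in[0,\infty)^k:\sum t_j\le1\}$, put
\[
I_0=\int G^2,\qquad I_i=\int\Big(\int_0^\infty G\,dt_i\Big)^2\prod_{j\ne i}dt_j\qquad(1\le i\le k).
\]
Maynard \cite[Proposition 4.3]{Maynard} proved that the supremum of $(I_1+\cdots+I_k)/I_0$ exceeds $\log k-2\log\log k-2$ once $k$ exceeds an effective absolute constant. Since $k\ge e^{16/\delta}$, we may assume that $k$ is this large by increasing $R$ at the outset. By approximation in $L^2$, we can then fix a smooth $G$, supported in the interior of the simplex, with
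\[
I_1+\cdots+I_k>\tfrac12I_0\log k.
\]
Choose $F\in C_c^\infty(\R^k)$ so that $F(\mathbf t)=\int_{t_1}^\infty\cdots\int_{t_k}^\infty G$ on $[0,\infty)^k$. Then $\lambda_{\bd}=0$ unless $d_1\cdots d_k\le z$. Define
\[
w(\by)=\rho(\by)\Big(\sum_{\bd\mid L(\by)}\lambda_{\bd}\Big)^2.
\]
The divisor bound gives $w(\by)\le\rho(\by)x^{o(1)}$.

When we expand the square, the tuples $([d_j,e_j])_j$ have least common multiple $q\le z^2=x^\delta$, and each arises at most $\tau(q)^{2k}$ times. Hence \eqref{eqn:BV1} and Lemma \ref{lem:sieve} give
\begin{equation}
\label{eqn:S1}
\sum_{\by}w(\by)=(I_0+o(1))V\mathfrak B^{-k}.
\end{equation}
If $\rho(\by)\ne0$ and $L_i(\by)$ is prime, then only tuples with $d_i=1$ contribute to $w(\by)$. By Lemma \ref{lem:geometry}, the points at which $L_i(\by)$ is a higher prime power have total weight $O(x^{-1/3})$, which is negligible because $V\ge x^{-2\eta}$. We may therefore use \eqref{eqn:BV2}, followed by Lemma \ref{lem:sieve} in $k-1$ variables for $F|_{t_i=0}$ and $g^{(i)}$. This gives
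\begin{equation}
\label{eqn:S2}
\sum_{L_i(\by)\text{ prime}}w(\by)\log L_i(\by)=(I_i+o(1))\frac{W}{\varphi(W)}V\mathfrak B^{1-k}=(I_i+o(1))V\mathfrak B^{-k}\log z.
\end{equation}

Let $\nu(\by)$ be the number of $i$ for which $L_i(\by)$ is prime. Since $\log L_i(\by)\le2\LL$ on the support of $w$, it follows from \eqref{eqn:S1} and \eqref{eqn:S2} that
\[
\sum_{\by}w(\by)\big(\nu(\by)-m+1\big)\ge\Big(\frac{\delta}{8}\log k-m+1+o(1)\Big)I_0V\mathfrak B^{-k}\gg V\mathfrak B^{-k}.
\]
Thus there are indices $i_1<\cdots<i_m$ such that the points $\by$ at which $L_{i_1}(\by),\ldots,L_{i_m}(\by)$ are all prime satisfy $\sum\rho(\by)\ge Vx^{-o(1)}\ge x^{-2\eta}$. By Lemma \ref{lem:geometry}, each such point of positive weight gives a solution of \eqref{eqn:system} with $b_j=a_{i_j}$. The same lemma shows that $p_1=L_{i_1}(\by)$ takes $\gg x^{1-2\eta}$ different values, all at most $Y=2x^{1+\delta}$. As $\eta\le\epsilon/4$, this is at least $Y^{1-\epsilon}$ values when $x$ is large. Finally, some choice of $i_1,\ldots,i_m$ occurs for infinitely many $D_0$.
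\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:rational} and \ref{cor:powers}]
Take $\epsilon=\frac12$, $m=2$, and $k=k_0=\lceil e^{16/\delta}\rceil$ in Theorem \ref{thm:main}.

For part (1) of Corollary \ref{cor:rational}, we use the sets introduced by Heath-Brown \cite{HB2}, in which $a'-a$ divides $a$ for all elements $a<a'$. If $\mathcal A$ is such a set and $P$ is a multiple of the product of its elements, then $\{P\}\cup(P+\mathcal A)$ is another. Starting from $\{1\}$, we reach such a set with $k_0$ elements. By taking $P$ large at the last step, we ensure that $a_k\le(1+\delta)a_1$, and that each ratio $a_j/a_i$ with $i<j$ has the form $1+1/N$ with $N$ as large as we please. Hence for infinitely many $N$, the inequality
\[
0<p^{1+1/N}-q<p^{-\delta/2}
\]
has infinitely many solutions in primes $p,q$. This proves part (1). These solutions satisfy $q\le p^{1+\delta}$ and $0<p^{N+1}-q^N\ll_Nq^{N-1}p^{-\delta/2}$, so Corollary \ref{cor:powers} holds with $\delta_0=\delta/3$.

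For part (2), let $c_0=(1+\delta)^{1/k_0}$. If $c=u/v$ lies in $(1,c_0)$, take $a_j=u^{j-1}v^{k_0-j}$, so that $a_j/a_i=c^{j-i}$.

For part (3), form a graph on the integers in $[M/2,(1+\delta)M/2]$ by joining $a<a'$ whenever $a'/a\in\mathcal C$. By Theorem \ref{thm:main}, it has no independent set of size $k_0$. Tur\'an's theorem then gives at least $c_2M^2$ edges for large $M$, where $c_2>0$ is absolute. Let $g_0=\lceil2/c_2\rceil$. At most $M^2\sum_{g>g_0}g^{-2}\le c_2M^2/2$ edges have $\gcd(a,a')>g_0$, and each rational number arises from at most $g_0$ of the others. We are left with $\gg M^2$ distinct elements of $\mathcal C\cap(1,2)$, each with denominator at most $M$.
\end{proof}

\end{document}
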